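\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\title[Complex curves and Wermer sets]{Complex curves and Wermer sets as singularities of the complex Monge-Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exact regularity under which the singularities of the complex Monge-Amp\`ere equation are complex curves. Suppose that a solution with positive H\"older density is Lipschitz in $\C^2$, or of class $\mathcal C^{1,1-2/n}$ in $\C^n$. We prove that its singular set is a disjoint union of smooth complex curves along which the solution is harmonic. This is a complex counterpart of Caffarelli's theorem on singular convex solutions. For every weaker modulus of smoothness we construct a solution with density one whose singular set is nonempty, equals its minimum set, and contains no analytic disc.
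\end{abstract}
\maketitle

\section{Introduction}
Singularities of the complex Monge-Amp\`ere equation are closely tied to minimum sets. The basic example $(1+|z_n|^2)|(z_1,\dots,z_{n-1})|^{2-2/n}$ of B\l ocki \cite{Bl99} has a smooth positive density and is singular exactly on its minimum set, a complex line. S.~Dinew and \.Z.~Dinew studied analytic subsets of minimum sets in \cite{DD16a}. In \cite{DD16b} they constructed fractal minimum sets and transferred to $\C^n$ a lemma of Caffarelli on lower and upper differential tests. The model for this line of research is the following theorem.

\begin{theorem}[Caffarelli \cite{Ca90}]
Let $v$ be a convex solution of $\det D^2v=f$, where $f$ is positive and H\"older continuous. If $v$ is not $\mathcal C^2$ near a point, then that point is interior to a segment on which $v$ is affine.
\end{theorem}

Consider now a continuous plurisubharmonic solution, in the sense of Bedford and Taylor, of
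\begin{equation}\label{ma}
\det(u_{i\bar j})=f\quad\text{in }\Omega\subset\C^n,\qquad n\geq2,\quad 0<f\in\mathcal C^{\beta}_{loc}(\Omega),\quad 0<\beta<1.
\end{equation}
Its {\it singular set} $\Sigma$ is the complement of the largest open set on which $u$ is $\mathcal C^2$. The natural substitute for a segment is a {\it harmonic disc}: a nonconstant holomorphic map $\phi$ from the unit disc to $\Omega$ such that $u\circ\phi$ is harmonic. Harmonic discs lie in $\Sigma$, because $u$ is strictly plurisubharmonic elsewhere. The problem is the converse. Collins and Mooney \cite{CM17} pointed out that it is unknown whether all singularities arise as analytic subvarieties, and that no geometric condition analogous to strict convexity is known to force regularity.

Earlier work gives conditions under which $\Sigma$ is empty. B\l ocki and Dinew \cite{BD11} proved this for smooth $f$ and $u\in W^{2,p}$, $p>n(n-1)$. Deng, Hu, Huang, Liu, Sheng and Zhang \cite{DH+26}, improving on \cite{LLZ18}, recently proved it for $u\in\mathcal C^{1,\alpha}$, $\alpha>1-2/n$. In the other direction, Wang and Wang \cite{WW26} constructed very irregular solutions. We describe $\Sigma$ in the first class in which it can be nonempty, and we show that the description fails in every larger one. Put
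$$\gamma=2-\frac2n,\qquad S_\xi u(z)=u(z+\xi)+u(z-\xi)-2u(z).$$

\begin{theorem}\label{main}
{\rm (a)} Let $u$ solve \eqref{ma} and suppose that, locally uniformly in $\Omega$,
\begin{equation}\label{zyg}
|S_\xi u|\leq C|\xi|^{\gamma}.
\end{equation}
Then through every point of $\Sigma$ there passes exactly one germ of a complex curve along which $u$ is harmonic, and this germ is smooth. Thus $\Sigma$ is a disjoint union of injectively immersed Riemann surfaces, and $u$ is a classical solution if and only if it has no harmonic disc.

{\rm (b)} Let $n\geq 2$ and let $\omega$ be a positive nondecreasing function with $\omega(r)/r^\gamma\to\infty$ as $r\to0^+$. There is a continuous solution $u\geq0$ of $\det(u_{i\bar j})=1$ in the unit ball, with $|S_\xi u|\leq C\omega(|\xi|)$ locally uniformly, such that $\Sigma=\{u=0\}$ is nonempty and contains no analytic disc.
\end{theorem}

For $n\geq3$ condition \eqref{zyg} means that $u\in\mathcal C^{1,1-2/n}_{loc}$. For $n=2$ it holds for all locally Lipschitz functions. It also holds for solutions with $f=1$ in a ball whose boundary values have this regularity (Proposition \ref{bt}).

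The proof of (a) has the following steps:
\begin{itemize}
\item at a singular point $x$, the solution touches the maximal plurisubharmonic function with the same boundary values (Corollary \ref{flat});
\item we build Ricci-flat metrics for which a large multiple of $u$ is a strict subsolution, and the contact keeps $x$ at bounded distance from the boundary;
\item the exponent $\gamma$ is exactly what prevents these metrics from collapsing;
\item the Euclidean coordinates converge to a holomorphic map of rank one on the limit space, and its image is the curve.
\end{itemize}
The last three steps use only a lower bound for the density (Theorem \ref{curves}), so they also apply to minimum sets. They rest on Cheeger-Colding theory and on the peak sections of Donaldson and Sun \cite{DS14}.

Part (b) uses repeated ramification, an idea of Wermer \cite{We82} which Dujardin \cite{Du10} applied to the homogeneous equation. Here one must also keep the density bounded below and exclude any further singularities.

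\section{Preliminaries}

\subsection{Notions from pluripotential theory}
We write $\D$ for the unit disc, $\B$ for the unit ball of $\C^n$, $\lambda$ for the Lebesgue measure, and $d^c=i(\bar\partial-\partial)$. The Bedford-Taylor measure $\MA(u)$ is normalized to have density $\det(u_{i\bar j})$ for smooth $u$. For $1\leq\kappa\leq2$, the class $\Lip(\kappa)$ consists of Lipschitz functions if $\kappa=1$ and equals $\mathcal C^{1,\kappa-1}$ otherwise.

Fix a smooth kernel $\eta(\zeta)=\eta_0(|\zeta|^2)$ of integral one, where $\eta_0\geq0$ is nonincreasing and positive exactly on $[0,1)$. Put
$$u_r(z)=\int u(z+r\zeta)\eta(\zeta)\,d\lambda(\zeta),\qquad U(z,s)=u_{e^s}(z).$$
The functions $\eta_1=\frac12\int_{|\zeta|^2}^\infty\eta_0$ and $\eta_2=-\operatorname{div}(\zeta\eta_1)=|\zeta|^2\eta-2n\eta_1$ are bounded in modulus by $C\eta$, and $\int\eta_2=0$. With $r=e^s$, integration by parts gives
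\begin{equation}\label{der}
U_s=r^2\int\Delta u(z+r\zeta)\eta_1(\zeta),\qquad U_{ss}=2U_s+r^2\int\Delta u(z+r\zeta)\eta_2(\zeta).
\end{equation}
In particular, for subharmonic $u$,
\begin{equation}\label{riesz}
\Delta u_r(z)\leq Cr^{-2n}\Delta u(B(z,r))\leq Cr^{-2}(u_{4r}-u)(z).
\end{equation}
Suppose that $u_r-u\leq Mr^\kappa$ on an open set for small $r$, where $0<\kappa<2$. Using \eqref{riesz} and summing the second differences of the Newton kernel over dyadic annuli, we get $|S_\xi u|\leq C(M+\sup|u|)|\xi|^\kappa$ on compact subsets. For $\kappa\neq1$ such a bound on second differences is equivalent to $u\in\mathcal C^{\kappa}$ or $u\in\mathcal C^{1,\kappa-1}$ locally.

We use the comparison principle, the solvability of the Dirichlet problem in a ball for continuous data \cite{BT76}, and the smoothness of the solution for smooth data with positive density \cite{CKNS85}. We also use the following facts, for continuous $u$ and $f$ (see \cite{BT76}, \cite{EGZ11}).
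\begin{itemize}
\item If $\MA(u)\geq f$, then $\det((u_r)_{i\bar j})^{1/n}\geq(f^{1/n})_r$. Hence the absolutely continuous part of $(u_{i\bar j})$ has determinant at least $f$.
\item If $\MA(u)=f$ and a smooth $q$ touches $u$ from below at $x$, with $(q_{i\bar j}(x))\geq0$, then $\det(q_{i\bar j}(x))\leq f(x)$.
\end{itemize}

\begin{theorem}[\cite{LLZ18}, Theorem 1.2]\label{llz}
A solution of \eqref{ma} of class $\mathcal C^{1,\alpha}$, with $\alpha<1$ sufficiently close to $1$ in terms of $n$ and $\beta$, is locally of class $\mathcal C^{2,\beta}$.
\end{theorem}

\begin{definition}
Let $u$ be plurisubharmonic in a ball $B$ and continuous on $\overline B$. Let $h_B\geq u$ solve $\MA(h_B)=0$ with $h_B=u$ on $\partial B$. The {\it flat set} of $u$ in $B$ is $Z_B=\{z\in B: h_B(z)=u(z)\}$.
\end{definition}

The next estimate is the argument of \cite{BT76} with automorphisms of the ball. We recall the proof because we shall reuse it.

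\begin{proposition}\label{bt}
Let $\MA(u)=1$ in $\B$ and $u=\varphi$ on $\partial\B$, where $\varphi\in\Lip(\kappa)$ on $\overline\B$. On a compact set $K\subset\B$ and for small $\xi$ we have
$$S_\xi u\leq C_K(1+\|\varphi\|_{\Lip(\kappa)})|\xi|^\kappa.$$
If $\kappa<2$, the same bound holds for $|S_\xi u|$.
\end{proposition}
\begin{proof}
Let $T_a$ be the standard automorphism of $\B$ with $T_a(a)=0$. For $a\in K$ put $L_\pm=T_{a\pm\xi}^{-1}\circ T_a$. Then $L_\pm(a)=a\pm\xi$, and in $\mathcal C^1(\overline\B)$ we have $L_\pm-\mathrm{id}=O(|\xi|)$ and $L_++L_--2\,\mathrm{id}=O(|\xi|^2)$. By Minkowski's determinant inequality,
$$V=\tfrac12(u\circ L_++u\circ L_-)+C|\xi|^2(|z|^2-1)$$
satisfies $\MA(V)\geq1$. On $\partial\B$ we have $V\leq\varphi+C\|\varphi\|_{\Lip(\kappa)}|\xi|^\kappa$. Compare $V$ with $u$ and evaluate at $a$. Averaging over $\xi$ bounds $u_r-u$, which gives the last statement.
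\end{proof}

\subsection{Notions related to Ricci-flat metrics}
Let $v$ be smooth and strictly plurisubharmonic in $\B$, with constant $\det(v_{i\bar j})$. The metric $|\xi|_g^2=\sum v_{i\bar j}\xi_i\bar\xi_j$ is Ricci-flat. Its volume form is $\det(v_{i\bar j})\,d\lambda$ and its Laplacian is $\Delta_g=4\sum v^{i\bar j}\partial_i\partial_{\bar j}$. On relatively compact $g$-balls we may use the Bishop-Gromov and Laplacian comparison theorems, and the Cheng-Yau estimate \cite{CY75}
$$|\nabla H|_g(y)\leq C_n\rho^{-1}\operatorname{osc}_{B_g(y,\rho)}H\qquad\text{if }\Delta_gH=0.$$

Consider a sequence $g_l$ of such metrics, with potentials $v_l$ and balls $B_l$. Suppose that for some points $x_l$ and fixed $a,c>0$,
\begin{equation}\label{nc}
B_l(x_l,10a)\Subset\B,\qquad \Vol_{g_l}B_l(x_l,a)\geq c.
\end{equation}

\begin{theorem}[\cite{An90}, \cite{CC97}, \cite{CCT02}]\label{cc}
A subsequence of the balls $B_l(x_l,2a)$ converges in the Gromov-Hausdorff sense to a metric ball $X$ with center $x_\infty$. Outside a closed set of Hausdorff dimension at most $2n-4$, the space $X$ is a K\"ahler manifold $X_{reg}$. On compact subsets of $X_{reg}$ the metrics and complex structures converge smoothly. The set $X_{reg}$ is dense and meets each connected open set in a connected set. Every tangent cone of $X$ is a metric cone with the same properties, and on its regular part the squared distance from the vertex is a K\"ahler potential.
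\end{theorem}

By the dimension bound and the upper volume bound, the singular sets of $X$ and of its tangent cones have zero $W^{1,2}$ capacity.

The following proposition is a local form of results of Donaldson and Sun \cite{DS14}, \cite{DS17}. They work with compact manifolds, so we repeat their argument in our setting.

\begin{proposition}\label{ds}
Along the subsequence of Theorem \ref{cc} the following hold.

{\rm (i)} For every sufficiently small $\rho>0$ there are $N,L$ and, for large $l$, holomorphic maps $F_l:B_l(x_l,2\rho)\to\C^N$ with $F_l(x_l)=0$, $|dF_l|_{g_l}\leq L$, and $|F_l|>1$ on $\partial B_l(x_l,\rho)$.

{\rm (ii)} If $\vartheta$ is continuous near $x_\infty$ and holomorphic on the regular part, then on some smaller ball it is a uniform limit of holomorphic functions $\vartheta_l$ on the corresponding $g_l$-balls.
\end{proposition}
\begin{proof}
For an integer $m\geq a^{-2}$ put $|s|_m=|s|e^{-mv_l/2}$, and take $L^2$ norms with this weight and the metric $mg_l$. The volume form is a constant multiple of $\lambda$. So H\"ormander's theorem gives, for each $\sigma\in\mathcal C_c^\infty(\B)$, a holomorphic $s$ with $\|s-\sigma\|\leq C_n\|\bar\partial\sigma\|$.

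For holomorphic $s$, the Bochner formula and Moser iteration (\cite{DS14}, Proposition 2.1) bound $|s|_m$ and its $mg_l$-gradient at a point of $B_l(x_l,a)$ by $K$ times the $L^2$ norm of $s$ on the unit $mg_l$-ball about that point. Here $K$ is independent of $l$ and $m$.

{\it Claim.} Let $p\in B(x_\infty,a/2)$, $p_l\to p$ and $\eps>0$. There are $m$ and, for large $l$, holomorphic functions $s_l$ with the following properties on $B_l(x_l,a)$: the functions $|s_l|_m$ and their gradients are uniformly bounded, $|s_l|_m(p_l)=1$, and $|s_l|_m\leq1/2$ outside $B_l(p_l,\eps)$.

Take a tangent cone at $p$, obtained by multiplying the metric by integers $\mu\to\infty$. Let $R$ be the distance from its vertex, so that $\int e^{-R^2}\leq\pi^n$. Fix a regular point $q$ with $R(q)$ small in terms of $K$ and $n$. Given $\delta>0$, choose a smooth $0\leq\chi\leq1$, compactly supported in the regular part, with $\int|\nabla\chi|^2e^{-R^2}<\delta^2$. We can arrange that $\chi=1$ on a neighborhood of $q$ independent of $\delta$. The support of $\chi$ lies in $(b^{-1},b)\times Y$, where $Y$ is a smoothly bounded, relatively compact domain in the regular part of the link.

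The torus $H^1(Y,\mathbb R)/H^1(Y,2\pi\mathbb Z)$ is compact. By the pigeonhole principle there is $M$ such that each of its elements has a multiple, by an integer $1\leq t\leq M$, represented by a closed form of sup norm less than $\delta/b$.

Let $O=(b^{-1}M^{-1/2},b)\times Y$. For $\mu$ large and then $l$ large, a neighborhood of $\overline O$ embeds in $B_l(p_l,\eps/2)$ so that $\mu g_l$ and the complex structure are as close as we wish to those of the cone. Put $\psi=(\mu v_l-R^2)/2$. The exact form $dd^c\psi$ is then as small as we wish, so by Hodge theory $d^c\psi$ is a closed form plus an arbitrarily small one. Let $\chi_t$ be $\chi$ composed with the dilation by $\sqrt t$. It follows that for some $t\leq M$ and some $\theta:O\to\mathbb R/2\pi\mathbb Z$ we have $|t\,d^c\psi-d\theta|\leq2\delta$ on the support of $\chi_t$, in the metric $t\mu g_l$.

With $m=t\mu$, the function $\sigma=\chi_te^{t\psi+i\theta}$ satisfies
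$$|\sigma|_m=\chi_te^{-tR^2/2},\qquad \|\sigma\|\leq C_n,\qquad\|\bar\partial\sigma\|\leq C_n\delta.$$
Let $s$ be its holomorphic correction. Near the point $q/\sqrt t$ we have $|\bar\partial\sigma|\leq C\delta|\sigma|$, so the interior elliptic estimate gives $|s-\sigma|_m\leq C_q\delta$ at that point. For small $\delta$ we thus have $|s|_m\geq1/2$ there, and the gradient bound gives $|s|_m(p_l)\geq1/4$. If $\mu$ is large, $\sigma$ vanishes on the unit $mg_l$-ball about any point outside $B_l(p_l,\eps)$. At such points $|s|_m\leq C_nK\delta\leq1/8$. Raise $s$ to the power $M!/t$, so that $m$ no longer depends on $l$, and normalize. This proves the claim.

(i) The claim at $x_\infty$ gives $s^0_l$ with $|s^0_l|_m\geq1/2$ on $B_l(x_l,3\rho)$ for all small $\rho$. Let $p$ be at distance $\rho$ from $x_\infty$, and take $s_l$ and $s_l'$ from the claim at $p$ and at $x_\infty$, with $\eps<\rho$. After taking powers, the three functions have the same $m$. The quotients $s_l/s^0_l$ and $s'_l/s^0_l$ are uniformly bounded, hence have uniformly bounded gradients on $B_l(x_l,2\rho)$. The difference of their moduli is bounded below by a positive constant at $p_l$ and is negative at $x_l$. Finitely many such pairs therefore separate $x_l$ uniformly from $\partial B_l(x_l,\rho)$. Subtract their values at $x_l$ and multiply by a large constant.

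(ii) Take $\rho$ small. The open set $\{z\in B_l(x_l,\rho):|F_l|<1\}$ is pseudoconvex and contains a $g_l$-ball of fixed radius about $x_l$. On it the weight $-\log|s^0_l|_m^2$ is uniformly bounded and has complex Hessian $mg_l$. Cut $\vartheta$ off near the singular set, by cutoffs whose Dirichlet integrals tend to zero, and transplant it by the smooth convergence. Along a diagonal sequence the $\bar\partial$ of the result tends to zero in $L^2$. H\"ormander's theorem gives holomorphic $\vartheta_l$ converging to $\vartheta$ in $L^2$. The mean value and gradient estimates make the convergence uniform on a smaller ball.
\end{proof}

\section{Results}

\subsection{Lower tests on the singular set}
In \cite{DD16b} a strictly plurisubharmonic lower test was shown to produce an upper test. We need to know that such a lower test cannot exist on $\Sigma$. We touch $u$ by its own averages, as in \cite{DH+26}, and let the radius vary with the point, as in the regularization method of Kiselman and Demailly.

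\begin{proposition}\label{lmp}
Let $u$ be a locally H\"older continuous solution of \eqref{ma}, and let $q$ be smooth and strictly plurisubharmonic near $x\in\Sigma$. Then $(q-u)|_\Sigma$ has no local maximum at $x$.
\end{proposition}
\begin{proof}
Suppose that it has. Subtract from $q$ a small multiple of $|z-x|^2$ and a constant. We obtain a ball $B$ centered at $x$, with $q$ plurisubharmonic near $\overline B$, and $t>0$ such that $w=u-q$ satisfies
$$w(x)=\theta,\qquad w\geq\theta\ \text{ on }\Sigma\cap\overline B,\qquad w\geq\theta+t\ \text{ on }\Sigma\cap\partial B.$$
The number $\theta>0$ is at our disposal. Let $E=\{z\in\overline B:w\geq0\}$ and
$$E_0=\{z\in E:w=0\}\cup\{z\in E\cap\partial B:w\leq t\}.$$
The compact set $E_0$ misses $\Sigma$, so $U-u\leq Ce^{2s}$ on it for $s$ very negative. For some $\alpha\in(0,1)$, the quantities $U-u$, $U_s$ and $e^s|\nabla_zU|$ are at most $C_0e^{\alpha s}$ on $\overline B$.

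Fix $\kappa\in(1,2)$. For large $A$ put $s_1=-\frac2\alpha\log A$ and
$$G(z,s)=U(z,s)-u(z)-A^{4/\alpha}e^{\kappa(s+Aw(z))},\qquad z\in E,\ s\leq s_1.$$
We claim that for all large $A$,
\begin{equation}\label{claim}
G\leq C_0e^{-\alpha tA}.
\end{equation}
Otherwise $G$ attains a larger maximum at some $(z_0,s_0)$, and necessarily $s_0>-tA$ and $z_0\notin E_0$. Since $U-u<1$, positivity of $G$ gives $s_0<s_1$ and $s_0+Aw(z_0)<0$. Thus $w(z_0)<t$, and the maximum is interior. Differentiating in $s$, we get at this point
\begin{equation}\label{ss}
U_{ss}\leq\kappa U_s.
\end{equation}

Let $c=U(z_0,s_0)-u(z_0)$. The function
$$y\mapsto y+c-U\big(z,s_0+Aw(z_0)-A(y-q(z))\big)$$
has derivative at least one. By maximality it is nonnegative at $y=u(z)$ for $z$ near $z_0$, with equality at $z_0$. Its zero $\tilde q(z)$ is therefore a smooth function touching $u$ from below at $z_0$. We have
$$\tilde q(z)=U(z,\sigma(z))-c,\qquad \sigma=s_0+Aw(z_0)-A(\tilde q-q).$$
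Below, $o(1)$ refers to $A\to\infty$. Put $r=e^{s_0}$ and $a=AU_s(z_0,s_0)$, so that $0\leq a\leq C_0/A$. At $z_0$ we have $(1+a)\nabla\sigma=-A(\nabla_zU-\nabla q)$. Hence $b=2(\sigma_{z_1},\dots,\sigma_{z_n})(z_0)$ satisfies $r|b|=o(1)$.

Let $\Theta$ be the complex Hessian at $z_0$ of
$$U\big(z,s_0+\operatorname{Re}b\cdot(z-z_0)\big)=\int u\big(z+re^{b\cdot(z-z_0)}\zeta\big)\eta(\zeta)\,d\lambda(\zeta).$$
Then $\Theta=\int\eta\,dM$, where the matrix valued measure $M$ is the Levi form of $u$ at $z_0+r\zeta$, composed with the linear map $\xi\mapsto\xi+r(b\cdot\xi)\zeta$. This map is $I+o(1)$. By the chain rule, at $z_0$,
$$(1+a)(\tilde q_{i\bar j})=\Theta+a(q_{i\bar j})\geq\Theta\geq0.$$
As $\tilde q$ is a lower test, $\det\Theta\leq(1+o(1))f(z_0)$.

Let $\psi$ be continuous with $|\psi|\leq\eta$ and $\int\psi=0$. By concavity of $\det^{1/n}$, the matrices $\Theta_\pm=\int(\eta\pm\psi)\,dM$ have determinants at least $(1-o(1))f(z_0)$. Write $\Theta_\pm=\Theta^{1/2}(I\pm H)\Theta^{1/2}$. Then $-I\leq H\leq I$ and $\det(I-H^2)\geq1-o(1)$, so $H=o(1)$. Taking traces, we conclude that for each fixed continuous $\psi$ with $|\psi|\leq C\eta$,
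$$\int\Delta u(z_0+r\zeta)\psi(\zeta)=4\Big(\int\psi+o(1)\Big)\tr\Theta.$$
The function $\psi=(2-\kappa)\eta_1+\eta_2$ has positive integral. By \eqref{der} this gives $U_{ss}>\kappa U_s$, contrary to \eqref{ss}. So \eqref{claim} holds.

Given a very negative $s$, apply \eqref{claim} with $A=2|s|/(\alpha t)$. In the neighborhood of $x$ where $0<w<2\theta$ we obtain
$$U(z,s)-u(z)\leq C_0e^{2s}+C|s|^{4/\alpha}\exp\Big(\kappa s\Big(1-\frac{4\theta}{\alpha t}\Big)\Big).$$
Choose $\kappa$ close to $2$ and $\theta$ small. Then $u$ is $\mathcal C^{1,\alpha'}$ near $x$, with $\alpha'$ as close to $1$ as we like. Theorem \ref{llz} gives $x\notin\Sigma$, a contradiction.
\end{proof}

\begin{corollary}\label{flat}
If $u\in\mathcal C(\overline B)$ is a locally H\"older continuous solution of \eqref{ma} in a ball $B$, then $\Sigma\cap B=Z_B$.
\end{corollary}
\begin{proof}
Near a regular point we may add a small positive bump to $u$ and keep it plurisubharmonic, so $h_B>u$ there. Suppose that $h_B-u$ is positive somewhere on $\Sigma$. It vanishes on $\partial B$, so for small $r$ and $\eps$ the function $q=(h_B)_r+\eps|z|^2$, on a slightly smaller ball, contradicts Proposition \ref{lmp}.
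\end{proof}

\subsection{Complex curves through flat points}
Together with Corollary \ref{flat}, the next result proves Theorem \ref{main}(a).

\begin{theorem}\label{curves}
Let $u$ be a continuous plurisubharmonic function in $\Omega$ satisfying \eqref{zyg} and $\MA(u)\geq c_0>0$. If $B\Subset\Omega$ is a ball and $x\in Z_B$, then there is a harmonic disc centered at $x$. All harmonic discs centered at $x$ parametrize the same germ of a curve, and this germ is smooth.
\end{theorem}
\begin{proof}
After rescaling, $B=\B$ and $\MA(u)\geq2^n$. Write $h=h_\B$. Constants below do not depend on the small parameter $r$.

{\it Step 1: the metrics.} Put $k=r^{-\gamma}$, so that $k^n=r^{2-2n}$. The kernels $\eta$ and $D^2\eta$ are even, and the latter has integral zero. Hence \eqref{zyg} gives
$$0\leq u_r-u\leq Cr^\gamma,\qquad\|u_r\|_{\mathcal C^2(\overline\B)}\leq Cr^{\gamma-2}.$$
Let $v\in\mathcal C^\infty(\overline\B)$ be the plurisubharmonic solution of $\det(v_{i\bar j})=k^n$ with $v=ku_r$ on $\partial\B$, and let $g$ be its metric. Proposition \ref{bt} with $\kappa=2$, applied to $v/k$, bounds $g$ from above. The equation then bounds it from below. On a compact $K\subset\B$ we get
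\begin{equation}\label{two}
c_KI\leq(v_{i\bar j})\leq C_Kr^{-2}I.
\end{equation}
Put $\Psi=v-ku$. By the arithmetic-geometric mean inequality $\Delta_g(ku)\geq8n$ in the sense of distributions, while $\Delta_gv=4n$. With the comparison principle this gives
\begin{equation}\label{psi}
0\leq\Psi\leq k(h-u)+C,\qquad\Delta_g\Psi\leq-4n.
\end{equation}
In particular $\Psi(x)\leq C$.

{\it Step 2: distance to the boundary.} Fix a ball $B'$ with $x\in B'\Subset\B$. Let $d$ be the $g$-distance from $x$, and $R=\min_{\partial B'}d$. Laplacian comparison gives $\Delta_gd^2\leq4n$. So $\Psi+d^2$ is superharmonic on $B_g(x,R)$, and the minimum principle yields
$$R^2\leq\Psi(x)\leq C.$$
Let $\ell\subset\overline{B'}$ be a shortest path from $x$ to $\partial B'$. Its $g$-length is bounded above and its Euclidean length is bounded below. Hence at some $y\in\ell$ one of the coordinates, say $z_1$, satisfies $|dz_1|_g\geq c$. By \eqref{two} there is a fixed $a>0$ such that all $g$-balls of radius $10a$ centered on $\ell$ lie in a fixed compact subset of $\B$.

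{\it Step 3: the metrics do not collapse.} Let $O\subset\C$ be the open set $z_1(B_g(y,a))$, and let $\eps^2$ be its area. The Cauchy transform of the indicator of $O$ is bounded by $2\eps$ and differs from $\bar z_1$ by a holomorphic function on $O$. So there is a holomorphic $H$ on $B_g(y,a)$ with $|H-\operatorname{Re}z_1|\leq\eps$.

Since $|\operatorname{Im}H|\leq\eps$, the Cheng-Yau estimate gives $|\nabla\operatorname{Re}H|_g=|\nabla\operatorname{Im}H|_g\leq C\eps$ on $B_g(y,a/2)$. Thus $\operatorname{Re}z_1$ oscillates by at most $C\eps$ on this ball. A second application gives $|dz_1|_g(y)\leq C\eps$. Therefore $\eps\geq c$.

By the upper bound in \eqref{two}, the ball $B_g(y,2a)$ contains the Euclidean $cr$-neighborhood of $B_g(y,a)$. Its slice over each point of $O$ thus contains a ball of radius $cr$ in $\C^{n-1}$. By Fubini's theorem,
$$\Vol_gB_g(y,2a)\geq c\,k^nr^{2n-2}=c.$$
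Cover $\ell$ by a chain of a bounded number of balls whose consecutive centers are at most $a/2$ apart. The Bishop-Gromov inequality shows that \eqref{nc} holds at all the centers, including $x$.

Take a sequence $r_l\to0$ along which Theorem \ref{cc} applies at each center, and let $(X,x_\infty)$ be the limit at $x$. By \eqref{two} we may assume that the coordinates $z$ converge to a Lipschitz map $\pi:X\to\C^n$, holomorphic on $X_{reg}$. This map is not constant near $x_\infty$. Otherwise the identity theorem, applied to the successive limit balls of the chain, would make the Euclidean diameter of $\ell$ tend to zero.

{\it Step 4: the curve.} Take $\rho<a$ and $F_l$ from Proposition \ref{ds}, and assume that $F_l\to F$. The graphs
$$A_l=\{(z,F_l(z)):z\in B_l(x,\rho),\ |F_l(z)|<1\}$$
are closed $n$-dimensional submanifolds of $\B\times\{\zeta\in\C^N:|\zeta|<1\}$. On $A_l$ the Euclidean K\"ahler form $\omega_0$ is at most a fixed multiple of that of $g_l$, so the volumes of $A_l$ are bounded. By Bishop's theorem (see \cite{Ch89}), a subsequence converges as currents to a positive holomorphic chain, and as sets to its support $A\ni(x,0)$.

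By Laplacian comparison, the Green function of $B_l(x,2\rho)$ with pole $x$ is at least $c_n(d^{2-2n}-(2\rho)^{2-2n})$. Since $\Psi$ is nonnegative and superharmonic, the Riesz decomposition bounds the mass of $-\Delta_g\Psi$ on $B_l(x,\rho)$ by $C\Psi(x)\leq C$. Therefore
$$\int_{A_l}dd^cu\wedge\omega_0^{n-1}\leq\frac Ck\int_{B_l(x,\rho)}(4n-\Delta_g\Psi)\,dV_g\longrightarrow0.$$
As $u$ is continuous, $dd^cu\wedge[A]=0$. So $u(z)$ is pluriharmonic on the regular part of $A$.

By \eqref{two} and the equation, the product of the two smallest eigenvalues of $(v_{i\bar j})$ is at least $cr^{-2}$. Hence
$$\int_{A_l}(dd^c|z|^2)^2\wedge\omega_0^{n-2}\leq Cr_l^2\longrightarrow0.$$
So the map $z$ has rank at most one on the regular part of $A$.

The map $(\pi,F)$ sends a small ball about $x_\infty$ into $A$. The regular part of that ball is connected and dense, so the image lies in one irreducible component $A'$ of the germ of $A$ at $(x,0)$. By Step 3, $z$ is not constant on $A'$. Choose a holomorphic disc $\Phi$ in $A'$, centered at $(x,0)$, whose other points are regular points of $A$ at which $dz\neq0$. The image of $z\circ\Phi$ is an irreducible germ of a curve $\Gamma$ at $x$. Let $\nu:(\C,0)\to\Gamma$ be its normalization. The function $u\circ\nu$ is continuous and is harmonic off the origin. Hence $\nu$ is a harmonic disc.

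By the rank theorem, $A'\cap z^{-1}(\Gamma)$ contains a neighborhood in $A'$ of $\Phi(\tau)$ for each small $\tau\neq0$. So it is the whole irreducible germ $A'$. Since $\nu$ is a homeomorphism, near $x_\infty$ we have $\pi=\nu\circ\vartheta$, where $\vartheta$ is continuous and is holomorphic on $X_{reg}$. Proposition \ref{ds}(ii) gives $\rho'>0$ and holomorphic functions $\vartheta_l$, with values in a fixed small disc, such that
\begin{equation}\label{fact}
\sup_{z\in B_l(x,\rho')}|z-\nu(\vartheta_l(z))|\longrightarrow0.
\end{equation}

{\it Step 5: uniqueness and smoothness.} Let $\phi:\D\to Z_\B$ be a harmonic disc with $\phi(0)=x$. We show that $\phi$ maps a fixed neighborhood of $0$ into $B_l(x,\rho')$ for all large $l$.

By \eqref{psi} we have $0\leq\Psi\circ\phi\leq C$, and $\Delta(\Psi\circ\phi)=4|\phi'|_g^2$. By Jensen's formula the $g$-area of $\phi$ over $\{|\tau|<\eps\}$ is at most $m(\eps)=C/|\log\eps|$. Apply Proposition \ref{ds}(i) again, with some $\rho<\rho'$. Let $\sigma=\min(|F_l|,1)$ on $B_l(x,\rho)$ and $\sigma=1$ elsewhere. This function is $L$-Lipschitz for $g_l$.

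By the Cauchy-Schwarz inequality, some circle $|\tau|=\eps'\in(\eps/2,\eps)$ has image of $g$-length at most $C\sqrt{m(\eps)}$. For small $\eps$, the function $\sigma\circ\phi$ therefore oscillates by less than $1/10$ on it. Suppose that $\sigma\circ\phi$ reaches $1$ inside the circle. Then it takes both values $1/4$ and $3/4$ there. One of them, taken at $\tau_0$ say, is at distance more than $1/5$ from all the values on the circle. So $F_l\circ\phi$ maps a neighborhood of $\tau_0$ inside the circle properly into the ball of radius $1/5$ about $F_l(\phi(\tau_0))$. Lelong's area bound gives $\pi/25\leq L^2m(\eps)$, which is false for small $\eps$. Hence $\phi(\{|\tau|<\eps/2\})\subset B_l(x,\rho)$.

By \eqref{fact} and Montel's theorem, a subsequence of $\vartheta_l\circ\phi$ converges near $0$ to a holomorphic $b$ with $\phi=\nu\circ b$. So $\phi$ parametrizes $\Gamma$. In particular the germ $\Gamma$ lies in $Z_\B$, and we may repeat the argument with $\nu$ in place of $\phi$. Now $b$ is the identity, so
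$$d\vartheta_l(x)\big(\nu'(0)\big)=(\vartheta_l\circ\nu)'(0)\longrightarrow1.$$
Thus $\nu'(0)\neq0$, and $\Gamma$ is smooth.

Finally, take any two harmonic discs centered at $x$. Suitable restrictions of both map properly into a small ball $B$ centered at $x$, and the maximum principle gives $h_B=u$ along them. Running Steps 1--5 in this ball shows that they parametrize the same smooth germ.
\end{proof}

\begin{corollary}
Let $u\geq0$ be as in Theorem \ref{curves}, let $E=\{u=0\}$, and let $B\Subset\Omega$ be a ball. Every point of $B$ in the polynomial hull of $E\cap\partial B$ lies on a smooth complex curve contained in $E$.
\end{corollary}
\begin{proof}
At such a point $0\leq u\leq h_B\leq0$. Along the disc given by Theorem \ref{curves}, the function $u$ is harmonic, nonnegative and zero at the center.
\end{proof}

\begin{remark}
We do not claim that the curves are closed in $\Omega$, or that they fit together into a lamination.
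\end{remark}

\subsection{Wermer sets}
Let $P(z_1,z_n)$ be a polynomial which, as a polynomial in $z_1$, has positive degree and constant leading coefficient. Put $F=(P,z_2,\dots,z_{n-1})$ and $\Gamma=\{F=0\}\cap\overline\B$.

\begin{definition}
A pair $(P,\varphi)$ is {\it admissible} if:
\begin{enumerate}
\item $\Gamma$ meets $B(0,1/2)$, and $dP\neq0$ on $\Gamma$;
\item $\varphi$ is smooth and positive on $\overline\B\setminus\Gamma$, and $\varphi=|F|^\gamma e^\psi$ near $\Gamma$ for some $\psi\in\mathcal C^\infty(\overline\B)$;
\item $\varphi$ is plurisubharmonic and $\MA(\varphi)\geq1$ in $\B$.
\end{enumerate}
\end{definition}

For such a pair $\varphi\in\Lip(\gamma)$. Let $u$ and $h$ have boundary values $\varphi$ and densities $1$ and $0$. Then $0\leq\varphi\leq u\leq h$, and $h=0$ on $\Gamma$ by the maximum principle on this curve.

\begin{proposition}\label{exact}
For an admissible pair, $\{z\in\B:u=h\}=\Gamma\cap\B$.
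\end{proposition}
\begin{proof}
By Proposition \ref{bt} and Corollary \ref{flat}, the set on the left is $\Sigma$. Suppose that $y\in\Sigma\setminus\Gamma$, and take a ball $B\Subset\B\setminus\Gamma$ centered at $y$. For $a\in\overline B$ let $L_\pm$ be as in the proof of Proposition \ref{bt}.

On $\partial\B$ the function $\varphi\circ L_++\varphi\circ L_--2\varphi$ is $O(|\xi|^\gamma)$, and it is $O(|\xi|^2)$ outside any fixed neighborhood of $\Gamma$. Put $M=\max_{\overline\B}|F|$. For each $\eps>0$ and small $\xi$ it follows that
$$u\circ L_++u\circ L_-+\eps|\xi|^\gamma\log(|F|/M)-C_\eps|\xi|^2\leq2h$$
on $\partial\B$, and hence in $\B$. Evaluate at $a\in\Sigma\cap\overline B$, where $h=u$, and average over $\xi$. We find that $u_r-u=o(r^\gamma)$ uniformly on $\Sigma\cap\overline B$.

By \eqref{riesz}, all eigenvalues of the complex Hessian of $u_r$ are $o(r^{\gamma-2})$ on this set. Their product is at least one, and $(2-\gamma)(n-1)=\gamma$. So for small $r$ each of them exceeds $2r^\gamma$. Thus $q=u_r-r^\gamma|z-y|^2$ is strictly plurisubharmonic near $\Sigma\cap\overline B$. But $q-u$ is nonnegative at $y$ and negative on $\Sigma\cap\partial B$. This contradicts Proposition \ref{lmp}.
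\end{proof}

\begin{proposition}\label{ramify}
Let $(P,\varphi)$ be admissible and let $D\subset\D$ be an open disc. There is $a\in D$ such that for all small $\delta>0$ the polynomial
$$\tilde P=\delta^{-1}P^2-\delta(z_n-a)$$
belongs to an admissible pair $(\tilde P,\tilde\varphi)$. As $\delta\to0$, the functions $\tilde\varphi$ stay bounded in $\Lip(\gamma)$ and converge uniformly to $\varphi$.
\end{proposition}
\begin{proof}
We begin with a computation. Let $F$ and $W$ be holomorphic maps, with $W$ bounded. Use the identity $\partial\bar\partial e^\psi=e^\psi(\partial\bar\partial\psi+\partial\psi\wedge\bar\partial\psi)$ for $\psi=\gamma\log|F|+|W|^2$. It shows that, where $F\neq0$, the Levi form of $|F|^\gamma e^{|W|^2}$ is at least
\begin{equation}\label{levi}
c|F|^\gamma\big(|F|^{-2}|dF(\xi)|^2+|dW(\xi)|^2\big),\qquad c=c(n,\sup|W|)>0.
\end{equation}

The function $z_n$ has finitely many critical points on $\Gamma$. Choose $a\in D$ which is not a critical value, so that $P_{z_1}\neq0$ on $\Gamma\cap\{z_n=a\}$. Let $\tilde F$ and $\tilde\Gamma$ correspond to $\tilde P$. For $p\in\C^{n-1}$ put
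$$G(z,p)=|(p_1^2-z_n+a,p_2,\dots,p_{n-1})|^\gamma e^{|z|^2+|p|^2}.$$
From now on we substitute $p=F(z)/\delta$. Then $\delta^\gamma G=|\tilde F|^\gamma e^{|W|^2}$ with $W=(z,p)$, and $|p|\leq\sqrt2$ on $\tilde\Gamma$. Apply \eqref{levi} and the Cauchy-Binet formula, recalling that $n\gamma=2n-2$. On the tube $\{|p|\leq4\}$ we get
$$\MA(\delta^\gamma G)\geq cQ,\qquad Q=|d\tilde P|^2+|P_{z_1}|^2+|\tilde P/\delta|^{2n-2}|dP|^2.$$
The first term comes from the minors formed by $d\tilde F$ with $dz_1$ or $dz_n$. The second comes from $d\tilde F$ with $dp_1$, and the third from $dp$ with $dz_1$ or $dz_n$.

We claim that $Q\geq c>0$ on the tube for small $\delta$. Otherwise $Q\to0$ along points which converge, as $\delta\to0$, to a point of $\Gamma$. There $dP\neq0$. Since $d\tilde P=2p_1dP-\delta\,dz_n$, we get $p_1\to0$. Since $\tilde P/\delta=p_1^2-z_n+a\to0$, the limit point has $z_n=a$. It also has $P_{z_1}=0$, contrary to the choice of $a$.

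The claim implies that $d\tilde P\neq0$ on $\tilde\Gamma$, because $|d\tilde P\wedge dP|=\delta|P_{z_1}|$. It also gives $K$, independent of $\delta$, with $\MA(K\delta^\gamma G)\geq1$ on the tube. By Hurwitz's theorem, $\tilde\Gamma$ meets $B(0,1/2)$ for small $\delta$.

It remains to glue. For small $\delta$ we have $\varphi=\delta^\gamma|p|^\gamma e^\psi$ on the tube. Choose $t$ with $|p|^\gamma e^\psi-t<-1$ for $|p|\leq2$. Then choose a smooth radial plurisubharmonic $\theta(p)$ which vanishes for $|p|\leq2$, equals $c_1\log|p|+c_2$ for $|p|\geq3$, and satisfies $\theta-t>KG+1$ for $3\leq|p|\leq4$. Let $\widetilde\max$ be a regularized maximum that agrees with the maximum when its arguments differ by at least one. Put
$$\tilde\varphi=\begin{cases}\delta^\gamma\,\widetilde\max\big(|p|^\gamma e^\psi+\theta-t,\ KG\big),&|p|\leq4,\\
\varphi+\delta^\gamma(\theta-t),&|p|\geq3.\end{cases}$$
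This function equals $K\delta^\gamma G$ for $|p|\leq2$, and it is smooth and positive off $\tilde\Gamma$. Its complex Hessian dominates a convex combination of two positive matrices of determinant at least one. So $(\tilde P,\tilde\varphi)$ is admissible.

Finally, $\tilde\varphi-\varphi=\delta^\gamma H(z,F/\delta)$, where $H$ does not depend on $\delta$, is locally in $\Lip(\gamma)$, and equals $c_1\log|p|+c_2-t$ for $|p|\geq4$. This difference is bounded in $\Lip(\gamma)$ and is uniformly $O(\delta^\gamma|\log\delta|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Replacing $\omega$ by $\min(\omega,r^{1/2})$, we may assume that $\omega(r)\leq r^{1/2}$. Let $K_j$ be closed balls exhausting $\B$. Let $D_1,D_2,\dots$ list the discs in $\D$ with rational centers and radii, each of them infinitely often.

Start with $P_0=z_1$ and $\varphi_0=K|(z_1,\dots,z_{n-1})|^\gamma e^{|z|^2}$. By \eqref{levi} this pair is admissible for large $K$. Obtain $(P_j,\varphi_j)$ from $(P_{j-1},\varphi_{j-1})$ by Proposition \ref{ramify}, with $a_j\in D_j$ and a small $\delta_j$. Let $\Gamma_j$, $u_j$, $h_j$ be the associated curve and solutions.

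No holomorphic map $\phi:D_j\to\Gamma_j$ has last coordinate $\phi_n(\tau)=\tau$. Indeed, it would satisfy $(P_{j-1}\circ\phi)^2=\delta_j^2(\tau-a_j)$, and a square has no simple zero. Also, $z_n$ has finite fibers on $\Gamma_j$. By Montel's theorem there is a relatively open neighborhood $N_j$ of $\Gamma_j$ in $\overline\B$, within distance $1/j$ of it, which admits
\begin{enumerate}
\item no holomorphic $\phi:D_j\to N_j$ with $\phi_n(\tau)=\tau$;
\item no holomorphic $\phi:\D\to N_j$ with $\phi_n$ constant and $|\phi'(0)|\geq1/j$.
\end{enumerate}
On $K_j\setminus N_j$ both $u_j$ and $h_j-u_j$ have positive lower bounds, by Proposition \ref{exact}.

As $\delta_j\to0$, the comparison principle gives $u_j\to u_{j-1}$ and $h_j\to h_{j-1}$ uniformly. Meanwhile Proposition \ref{bt} gives $|S_\xi u_j|\leq C|\xi|^\gamma$ on $K_j$, with $C$ independent of $\delta_j$. Since $\omega(r)/r^\gamma\to\infty$, we can choose $\delta_j$ so that
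$$|S_\xi(u_j-u_{j-1})(z)|\leq2^{-j}\omega(|\xi|)\qquad\text{whenever }z\pm\xi\in K_j.$$
We also let $\delta_j$ decrease so fast that $u_j\to u$ and $h_j\to h$ uniformly on $\overline\B$, with $u>0$ and $h-u>0$ on every $K_j\setminus N_j$.

Then $u\geq0$, $\MA(u)=1$, $h=h_\B$, and $|S_\xi u|\leq C\omega(|\xi|)$ locally uniformly. In particular $u$ is locally H\"older continuous, so $\Sigma=\{u=h\}$ by Corollary \ref{flat}.

Every compact subset of $(\Sigma\cup\{u=0\})\cap\B$ lies in $N_j$ for all large $j$. Each of its points is therefore a limit of points of $\Gamma_j$, and at any such limit $0\leq u\leq h=0$. Hence $\Sigma=\{u=0\}$ in $\B$. This set is nonempty, because every $\Gamma_j$ meets $B(0,1/2)$.

Suppose that $\Sigma$ contains a nonconstant analytic disc. A relatively compact piece of it either is a graph over one of the discs $D_j$, or is an immersed disc on which $z_n$ is constant. This piece lies in $N_j$ for all large $j$, which contradicts property (1) or (2) of $N_j$.
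\end{proof}

\end{document}
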